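\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bn}{\mathbf n}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Stable solutions of Serrin's overdetermined problem in $\R^3$}
\author{Claude}
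\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth domain in $\R^3$ which carries a bounded stable
solution of Serrin's overdetermined problem, with a nonnegative $C^1$
nonlinearity, is a half-space. For these nonlinearities, stability
therefore restores the conjecture of Berestycki, Caffarelli and Nirenberg
in dimension three. We also prove that finite Morse index forces the
boundary to have finite total curvature and finitely many ends. If the
boundary has an unbounded component, both results extend to a class of
sign-changing nonlinearities. We assume no graph property, no growth
bound, and no nondegeneracy of the zeros of the nonlinearity. The main
step separates two facing sheets of the boundary by means of a convex
function of $\nabla u$, without computing their interaction. It yields a
curvature inequality on the boundary, to which the Gauss--Bonnet formula
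applies.
\end{abstract}

\maketitle

\section{Introduction}

We consider bounded solutions of the overdetermined problem
\begin{equation}\label{serrin}
 \begin{cases}
 -\Delta u=f(u),\quad u>0&\text{in }\Omega,\\
 u=0,\quad |\nabla u|=1&\text{on }\Sigma:=\partial\Omega .
 \end{cases}
\end{equation}
Throughout, $\Omega\subsetneq\R^n$ is a connected open set lying on one
side of its smooth boundary, $f\in C^1([0,\infty))$, and
$u\in C^2(\overline\Omega)$. These regularity assumptions are local.
Solutions are critical points, under variations of both the function and
its domain, of
\[
 \int_{\{u>0\}}\Bigl(\frac12|\nabla u|^2+W(u)\Bigr)\,dx,
 \qquad W(t)=\frac12-\int_0^tf .
\]
Let $\nu=\nabla u$ be the inner normal and $H=\divg_\Sigma\nu$. The second
variation is
\begin{equation}\label{Q}
 Q(\phi)=\int_\Omega\bigl(|\nabla\phi|^2-f'(u)\phi^2\bigr)
          +\int_\Sigma u_{\nu\nu}\,\phi^2,
 \qquad u_{\nu\nu}=-H-f(0);
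\end{equation}
compare \cite{CJK04} for $f=0$. We call $u$ \emph{stable} if $Q\geq0$ on
$C^1_c(\overline\Omega)$. The \emph{Morse index} is the supremum of the
dimensions of the subspaces on which $Q$ is negative definite. The model
stable solution is $g(x_n)$ in $\{x_n>0\}$, where
\begin{equation}\label{ode}
 -g''=f(g),\qquad g(0)=0,\qquad g'(0)=1,
\end{equation}
provided that $g$ is bounded and increasing.

Serrin \cite{Ser71} proved that a bounded domain admitting a solution is a
ball. Berestycki, Caffarelli and Nirenberg \cite{BCN97} conjectured that,
when $\R^n\setminus\overline\Omega$ is connected, $\Omega$ must be a
half-space, a ball, a round cylinder, or the complement of one of these.
The conjecture fails in this generality. Sicbaldi \cite{Sic10} found
periodic perturbations of cylinders for $n\geq3$, and Ros, Ruiz and
Sicbaldi \cite{RRS20} found nonradial exterior domains. For nonlinearities
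of Allen--Cahn type, del Pino, Pacard and Wei \cite{dPPW15} constructed
nonflat epigraphs for $n\geq9$. They also constructed domains in $\R^3$
whose boundaries follow large dilations of minimal surfaces of finite
total curvature.

In the positive direction, Ros, Ruiz and Sicbaldi \cite{RRS17} proved that
a planar domain with connected unbounded boundary is a half-plane, and Wang
\cite{W15} described planar solutions of finite Morse index for
Allen--Cahn type nonlinearities. In higher dimensions the half-space has
been characterized among epigraphs. After the first result in \cite{BCN97},
Farina and Valdinoci \cite{FV10} treated Lipschitz epigraphs for $n\leq3$.
For Allen--Cahn type nonlinearities, Wang and Wei \cite{WWs} treated
Lipschitz epigraphs in all dimensions and monotone solutions in epigraphs
for $n\leq8$.

These results correspond to Bernstein's theorem for minimal graphs. For
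minimal surfaces in $\R^3$, the graph condition can be replaced by
stability \cite{dCP79,FCS80,Pog81}, and finite index implies finite total
curvature \cite{FC85}. The stable Bernstein problem for \eqref{serrin}
asks whether the same statements hold. The obstacle is that a bounded
solution may a priori have energy of order $R^3$ in a ball of radius $R$,
while a logarithmic cutoff needs order $R^2$.

This obstacle has recently been overcome for related equations. Chan,
Fern\'andez-Real, Figalli and Serra \cite{CFFS} classified the stable
solutions of the Bernoulli problem and of the free boundary Allen--Cahn
problem in $\R^3$. The Allen--Cahn equation in $\R^3$ was settled by Liu,
Luo, Wang, Wei, Wei and Wu \cite{LLWWWW} and, independently, by Chan,
Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{CFFFS}. For finite
index and for higher dimensions, see the preprints
\cite{LWWW,OAI,GJLWWZ}. These works on the Allen--Cahn equation concern
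nondegenerate wells, for which neighbouring layers interact through
exponential tails. The proofs in \cite{LLWWWW,CFFFS} rely on the sharp
description of this interaction by Wang and Wei \cite{WW19}.

We solve the stable Bernstein problem for \eqref{serrin} in $\R^3$ under
either of the following assumptions.
\begin{itemize}
\item[(A)] $f\geq0$ on $[0,\sup u]$.
\item[(B)] $\Sigma$ has an unbounded component, and there is $\tau\geq0$
such that $W>0$ on $[0,\tau]$ and $f\geq0$ on $[\tau,\sup u]$.
\end{itemize}
Assumption (A) covers $f(u)=u-u^3$ and every nonnegative $f$, whatever its
zero set and order of vanishing. The condition on $f$ in (B) holds whenever
$f$ changes sign once on the range of $u$, from negative to positive.
Examples are $u^p-u$ and the bistable nonlinearities.

\begin{theorem}\label{stable}
Let $u$ be a bounded stable solution of \eqref{serrin} in
$\Omega\subset\R^3$, and assume \textup{(A)} or \textup{(B)}. Then, after
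a rigid motion, $\Omega=\{x_3>0\}$ and $u=g(x_3)$.
\end{theorem}

The same proof controls solutions of finite index. Here $A$ denotes the
second fundamental form of $\Sigma$.

\begin{theorem}\label{index}
Let $u$ be a bounded solution of \eqref{serrin} in $\Omega\subset\R^3$
with finite Morse index, and assume \textup{(A)} or \textup{(B)}. Then
$\int_\Sigma|A|^2<\infty$. Moreover, $\Sigma$ has finitely many
components, each of finite genus and with finitely many ends.
\end{theorem}

In shape optimization, the Neumann constant in \eqref{serrin} is the
multiplier of a volume constraint. The natural notion of stability is then
weaker. We obtain an analogue of da Silveira's theorem \cite{dS87} on
surfaces of constant mean curvature.

\begin{corollary}\label{volume}
Let $u$ be a bounded solution of \eqref{serrin} in $\Omega\subset\R^3$
with $\Sigma$ unbounded, and assume \textup{(A)} or \textup{(B)}. If
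$Q(\phi)\geq0$ for all $\phi\in C^1_c(\overline\Omega)$ with
$\int_\Sigma\phi=0$, then the conclusion of Theorem~\ref{stable} holds.
\end{corollary}

As far as we know, these statements are new even for $f(u)=u-u^3$. We do
not treat arbitrary sign-changing $f$, or dimensions $n\geq4$.

We use the Bernoulli theorem of \cite{CFFS} to bound the curvature of
$\Sigma$ at unit scale. We also use a scheme introduced in
\cite[Section~10]{CFFS} and developed in \cite{LLWWWW,CFFFS}: one isolates
a bounded group of nonflat points and applies the Gauss--Bonnet formula
outside it. Our passage from stability to an inequality on a surface is
different, and so is the final comparison. Under (A), the solution may
approach its limit at no definite rate, and there is no expansion for the
interaction of two sheets of $\Sigma$.

We now describe these two steps. Write $\sigma=|\nabla u|$ and
$\nu=\nabla u/\sigma$ in $\Omega$. Stability gives
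\[
 \int_\Omega\sigma^2|\nabla\nu|^2\eta^2\leq\int_\Omega\sigma^2|\nabla\eta|^2 .
\]
Suppose that two nearly flat sheets of $\Sigma$ face each other across
$\Omega$. Then $\nu$ is close to a direction $\bn$ near one sheet and to
$-\bn$ near the other. We take $\eta=\psi(\nu\cdot\bn)$, where $\psi=1$
near $1$, $\psi=0$ near $-1$, and $\sigma\psi(\nu\cdot\bn)$ is a convex
function of $\nabla u$. By convexity, the left side of the inequality pays
for the passage from $1$ to $0$. The remaining errors are controlled by the
Dirichlet energy away from the sheets, which is small because $u$ is
superharmonic there. Since we have no pointwise decay of the curvature,
$\bn$ must be allowed to rotate slowly across scales.

The resulting error is small at each scale, but it need not be summable
over scales. We therefore work on a bounded range of scales, and we measure
distance inside $\overline\Omega$. Let $\cE(s)$ be the integral of
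$\sigma^2|\nabla\nu|^2$ within distance $s$ of the isolated group. At most
two flat sheets can border a small connected part of $\Omega$. Hence the
area of $\Sigma$ in this neighbourhood is at most $Cs^2\cE(Cs)$. At a
radius $R$ where $\cE(s)/s^2$ is almost maximal, all cutoff errors become a
small fraction of $\cE(R)$, and this contradicts stability.

Section~2 contains the estimates at unit scale. Section~3 constructs the
test functions and proves the curvature inequality on $\Sigma$. Section~4
proves the area estimates, and Section~5 completes the proofs.

\section{Preliminary estimates and regions close to a half-space}

From now on $n=3$ and $u$ is a bounded solution satisfying (A) or (B). We
assume that $u$ is stable outside a compact set. Finite index implies this,
since otherwise there would be infinitely many negative directions with
disjoint supports. We fix a compact set $\cK_0\subset\overline\Omega$ and a
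Lipschitz function $0\leq\beta\leq1$, equal to one outside $\cK_0$, such
that $Q(\beta\phi)\geq0$ for all compactly supported Lipschitz $\phi$. If
$u$ is stable, we take $\cK_0=\varnothing$. Constants $c,C$ may depend on
$u$ and $f$.

We set $\cA=\sigma|\nabla\nu|$ where $\sigma>0$, and $\cA=0$ elsewhere in
$\R^3$. We write $K_\Sigma$ for the Gaussian curvature and
$d_\Sigma=\dist(\cdot,\Sigma)$. Let $\dd$ be the length distance in
$\overline\Omega$. We use Euclidean balls $B_s(x)$, $\dd$-balls
$\cB_s(x)\subset\overline\Omega$, geodesic balls $D_s(y)\subset\Sigma$,
and planar discs $B'_s$. Thus $D_s(y)\subset\cB_s(y)\subset B_s(y)$.

A bounded, compactly supported function $\eta$ on $\overline\Omega$ is
\emph{admissible} if it is locally Lipschitz on $\{\sigma>0\}$ and
$\sigma\nabla\eta$ is bounded. For such $\eta$, let
\[
 \cP(\eta)=\int_\Omega\bigl(\sigma^2|\nabla\eta|^2-\cA^2\eta^2\bigr).
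\]
The first lemma is the Sternberg--Zumbrun inequality \cite{SZ98} for
\eqref{serrin}.

\begin{lemma}\label{SZ}
The function $\sigma$ is bounded. There is $C_0\geq0$, with $C_0=0$ if $u$
is stable, such that for admissible $\eta$,
\begin{equation}\label{Ppos}
 \cP(\eta)\geq0\quad\text{if $\eta=0$ on $\cK_0$},\qquad
 \cP(\eta)\geq-C_0\quad\text{if $\eta=1$ on $\cK_0$}.
\end{equation}
For compactly supported Lipschitz $\eta:\R^3\to[0,1]$ and for $R\geq1$,
\begin{equation}\label{linear}
 \int\cA^2\eta^2\leq C\int_{\R^3}|\nabla\eta|^2+C,
 \qquad \int_{B_R(x)}\cA^2\leq CR .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\Omega$ and $s=d_\Sigma(x)\leq1$. Since $\Delta u$ is bounded,
Harnack's inequality gives $u\geq cu(x)-Cs^2$ on $B_{s/2}(x)$. Hopf's
barrier at a nearest boundary point then gives $1\geq cu(x)/s-Cs$. Thus
$u\leq Cd_\Sigma$, and interior estimates bound $\sigma$.

For admissible $\eta$, the functions $\sigma\eta$ and $\eta^2u_i$ are
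Lipschitz. We multiply $-\Delta u_i=f'(u)u_i$ by $\eta^2u_i$ and sum over
$i$:
\[
 \int_\Omega\bigl(|D^2u|^2\eta^2+2\sigma\eta\nabla\sigma\cdot\nabla\eta
     -f'(u)\sigma^2\eta^2\bigr)+\int_\Sigma u_{\nu\nu}\eta^2=0 .
\]
Since $|D^2u|^2=|\nabla\sigma|^2+\cA^2$ almost everywhere, this says that
$Q(\sigma\eta)=\cP(\eta)$. Hence $\cP(\beta\eta)\geq0$, which implies
\eqref{Ppos} and \eqref{linear}.
\end{proof}

We next use the main theorem of \cite{CFFS}. It states the following. Let
$G\subset\R^3$ be a smooth domain, and let $v>0$ be harmonic in $G$, with
$v=0$ and $|\nabla v|=1$ on $\partial G$. If $v$ is stable in the sense of
\eqref{Q} with $f=0$, then $D^2v\equiv0$ in $G$.

A \emph{boundary chart} of size $s$ at $y\in\Sigma$ is a region
\[
 \{|x'|<s,\ h(x')<x_3<s\}\subset\Omega,
\]
in coordinates with $y=0$ and $\nu(y)=e_3$, such that $h(0)=0$ and the
graph of $h$ lies in $\Sigma$. Other parts of $\Omega$ may pass just below
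this graph.

\begin{proposition}\label{unit}
The Hessian of $u$ is bounded. Every $y\in\Sigma$ has a boundary chart of
a fixed size, on which $h$ and $u$ have uniform $C^{2,1/2}$ bounds. There
is $s_0\in(0,1)$ such that $(z,s)\mapsto z+s\nu(z)$ embeds
$\Sigma\times(0,s_0)$ in $\Omega$ with Jacobian between $1/2$ and $2$, and
\begin{equation}\label{trace}
 |A(y)|^2\leq C\int_{D_{s_0}(y)}\int_0^{s_0}\cA^2(z+s\nu(z))\,ds\,dz .
\end{equation}
\end{proposition}

\begin{proof}
We first derive the other assertions from a Hessian bound, and then prove
that bound by a blow-up.

Suppose that $|D^2u|\leq C_1$ in $\overline\Omega\cap B_1(y)$. Then
$|A|\leq C_1$ there, so $\Sigma$ contains a graph through $y$ of a fixed
size. On a short vertical segment starting from this graph we have
$u_3\geq1/2$, so the segment cannot return to $\Sigma$. This gives the
chart, an interior tangent ball of fixed radius, and the embedding.

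Since $\sigma=1$ on $\Sigma$, we have $\partial_\nu u_i=u_{\nu\nu}u_i$
there. Hence $w_i=u_i/u_3$, $i=1,2$, satisfies
\[
 \divg(u_3^2\nabla w_i)=0\ \text{ in the chart},\qquad
 \partial_\nu w_i=0\ \text{ on the graph}.
\]
The coefficient is Lipschitz and the graph is $C^{1,1}$. The estimate for
the conormal problem bounds $\nabla w_i$ in $C^{1/2}$, on a smaller chart,
by its $L^2$ norm. Now $|\nabla w_1|+|\nabla w_2|$ is comparable to $\cA$,
and $w_i=-h_i$ on the graph. This proves \eqref{trace} and the bound for
$h$. Schauder estimates give the bound for $u$.

Suppose now that $D^2u$ is unbounded. Point selection gives
$x_j\to\infty$ and $\lambda_j=|D^2u(x_j)|\geq j$, with
$|D^2u|\leq2\lambda_j$ in $\overline\Omega\cap B_{j/\lambda_j}(x_j)$. Let
$u_j=\lambda_ju(x_j+\cdot/\lambda_j)$, extended by zero, and let
$\Sigma_j$ be its boundary. Interior estimates show that
$\dist(0,\Sigma_j)$ is bounded. A subsequence converges locally uniformly
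to a Lipschitz function $v\geq0$, harmonic in $\{v>0\}$. The convergence is
$C^2$ in boundary charts. Hence there is a component $G$ of $\{v>0\}$ on
which $D^2v\not\equiv0$. By the strong maximum principle, each
$z\in\partial G$ is a limit of points of $\Sigma_j$. Thus every point of
$G$ near $z$ lies in a limit chart, and
$|\nabla v|\leq1+2\dist(\cdot,\partial G)$ in $G$.

We claim that $m=\sup_G|\nabla v|\leq1$. Take points where
$|\nabla v|\to m$, and rescale the largest ball in $G$ about each of them
to $B_1$. We obtain nonnegative harmonic functions $v_k$ which vanish at a
point $\omega\in\partial B_1$, with slope at most one there. By the maximum
principle for the gradient, they converge to $m(1-x\cdot\omega)$. The
Poisson formula shows that $(1+t)^2v_k(t\omega)/(1-t)$ is nondecreasing on
$[0,1)$, so it is at most $4$. Letting $k\to\infty$ and then $t\to1$ proves
the claim.

The function $|\nabla v|^2$ is subharmonic and nonconstant in $G$. Hopf's
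lemma therefore gives $H=-v_{\nu\nu}>0$ on the graph of each limit chart.
Two limit charts at one point either agree near that point, or have
opposite normals and lie on opposite sides of their graphs. In the second
case the sum of their mean curvatures at that point is nonpositive, which
is impossible. Hence $G$ lies on one side of its $C^{2,1/2}$ boundary,
which is smooth by \cite{KN77}. The parts of $\{u_j>0\}$ converging to $G$
are bounded by sheets of $\Sigma_j$, so test functions can be restricted to
them. Stability thus passes to $v|_G$. This contradicts the theorem of
\cite{CFFS}.
\end{proof}

We call $y\in\Sigma$ \emph{$(L,\kappa)$-regular} if it has a boundary chart
of size $20L$ in which $\|h\|_{C^2}\leq\kappa$ and
$|\nabla u-g'(x_3-h)e_3|\leq\kappa$.

\begin{lemma}\label{profile}
Suppose that $y_j\in\Sigma$, $R_j\to\infty$ and
$\int_{\cB_{R_j}(y_j)}\cA^2\to0$. Then the solution $g$ of \eqref{ode} is
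bounded and $g'>0$ on $[0,\infty)$. In particular $g'\to0$ and
$g'\in L^2$. For any $L$ and $\kappa$, the point $y_j$ is
$(L,\kappa)$-regular for large $j$.
\end{lemma}

\begin{proof}
We move $y_j$ to the origin and $\nu(y_j)$ to $e_3$. By \eqref{trace}, the
boundaries contain graphs converging to $\{x_3=0\}$ in
$C^2_{\mathrm{loc}}$. Let $v$ be any limit of the solutions, extended by
zero. In a slab above the plane, $\nabla v$ has constant direction, so
$v=g(x_3)$. By unique continuation this holds for $0<x_3<\ell$, where
$\ell\in(0,\infty]$ is the first positive zero of $g$.

We pass to the limit in $Q$, using wide horizontal cutoffs placed away from
$\cK_0$. This gives
\[
 \int_0^\ell\bigl(\phi'^2-f'(g)\phi^2\bigr)+g''(0)\phi(0)^2\geq0
\]
for Lipschitz $\phi$ with compact support in $[0,\ell)$. If $g'$ had a
first zero $a<\ell$, then $g'1_{[0,a]}$ would make this form vanish. It
would be a minimizer, and hence of class $C^1$. But $g''(a)\neq0$ by
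uniqueness for \eqref{ode}. Thus $g'>0$ and $\ell=\infty$. Regularity
follows from Proposition~\ref{unit} and interior estimates.
\end{proof}

The next lemma isolates bounded groups of nonflat points. We use the
logarithmic cutoff argument of \cite[Section~3]{CFFFS}; see also
\cite[Section~10]{CFFS} and \cite[Section~2]{LLWWWW}.

\begin{lemma}\label{clusters}
Let $\ell,\delta,D>0$, and let $Z\subset\R^3$ satisfy
$\int_{B_\ell(z)}\cA^2\geq\delta$ for all $z\in Z$. Then every component of
$\bigcup_{z\in Z}B_D(z)$ is bounded.
\end{lemma}

\begin{proof}
We may assume that $D\geq\ell\geq1$. In this proof constants also depend on
$\ell,\delta,D$. Suppose that a component $\mathcal C$ is unbounded, and
let $Y$ be a maximal $2D$-separated subset of $Z\cap\mathcal C$. The set
$\mathcal C$ meets every sphere centred on $Y$. Together with
\eqref{linear}, this gives
\[
 ct\leq\#\bigl(Y\cap B_t(z)\bigr)\leq Ct\qquad(z\in Y,\ t\geq1).
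\]
Fix $z_0\in Y$ and put $Y_R=Y\cap B_R(z_0)$. For $1\leq t\leq R$, a
$t$-separated subset of $Y_R$ has at most $CR/t$ points. Therefore
$|\{\dist(\cdot,Y_R)<t\}|\leq CRt^2$. The logarithmic cutoff of
$\dist(\cdot,Y_R)$ between $\ell$ and $R$ has Dirichlet integral at most
$CR/\log(R/\ell)$. Now \eqref{linear} gives $cR\leq CR/\log(R/\ell)+C$,
which fails for large $R$.
\end{proof}

The following lemma is the only place where (A) or (B) is used.

\begin{lemma}\label{sign}
There is $L_0\geq2$ such that $\int_{B_{L_0}(x)}\cA^2\geq1/L_0$ whenever
$x\in\Omega$, $d_\Sigma(x)\geq L_0$ and $f(u(x))<0$.
\end{lemma}

\begin{proof}
Under (A) there are no such points, so we assume (B). The function
$\xi=W(u)-\sigma^2/2$ vanishes on $\Sigma$, and we extend it by zero.
Consider points $x_j\in\Omega$ with $\int_{B_j(x_j)}\cA^2\to0$. After
passing to a subsequence there are two cases.

If $d_\Sigma(x_j)$ is bounded, then $\xi(x_j)\to0$ by Lemma~\ref{profile},
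because $g'^2=2W(g)$. If $d_\Sigma(x_j)\to\infty$, the translates converge
to a bounded stable entire solution $v$ whose gradient has locally constant
direction. By unique continuation $v$ depends on one variable, and by
stability it is constant or monotone. Hence $f(\inf v)=0$, and
$\xi(x_j+\cdot)\to W(\inf v)$ locally uniformly.

By Sard's theorem we can choose $q\in(0,\min_{[0,\tau]}W)$ which is not a
critical value of $W$. In neither case can we have $\xi(x_j)=q$ for all
$j$. So there are $\ell,\delta>0$ with $\int_{B_\ell(x)}\cA^2\geq\delta$ on
$\{\xi=q\}$. By \eqref{linear}, the part of $\{\xi=q\}$ in any ball of
radius $R\geq1$ is covered by $CR$ balls of radius $2\ell$.

A segment with random endpoints in $B_R(x)$ meets a given ball of radius
$2\ell$ with probability at most $CR^{-2}$. The volume fraction $\theta$ of
$\{\xi>q\}$ in $B_R(x)$ therefore satisfies $\theta(1-\theta)\leq C/R$. Fix
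$R$ so large that this excludes $\theta=1/2$. By continuity in $x$, either
$\theta<1/2$ for all centres or $\theta>1/2$ for all centres.

By Lemma~\ref{clusters}, the unbounded component of $\Sigma$ contains
points $y_j$ with $\int_{B_j(y_j)}\cA^2<1/j$. Lemma~\ref{profile} then
provides a ball with $\theta=0$. Thus $\theta<1/2$ for all centres. If the
lemma were false, we would have a sequence of the second type with
$u(x_j)<\tau$. Then $W(\inf v)>q$, and $\theta=1$ for the ball $B_R(x_j)$
when $j$ is large. This is a contradiction.
\end{proof}

\section{Test functions near the boundary}

In this section we extend a cutoff function from one sheet of $\Sigma$ into
$\Omega$, so that it vanishes on the facing sheet. We first describe the
geometry of sheets with small total curvature. We then show that the
Dirichlet energy between them is small, and construct the extension.

Let $\eps_0>0$ be a small absolute constant. We say that $y\in\Sigma$ is
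\emph{$r$-flat} if
\[
 \int_{D_{10r}(y)}|A|^2\leq\eps_0 .
\]
Near such a point $\Sigma$ need not be a graph at scale $r$, but it has a
bi-Lipschitz parametrization \cite{Toro94,MS95}. We include a proof of the
version we need, which assumes nothing about area or topology. The bound
for the conformal factor follows Topping's proof \cite{Top97} of Wente's
inequality. The extension off the surface is of Beurling--Ahlfors type.

\begin{lemma}\label{chart}
Let $y$ be $r$-flat. There are a smooth map $T:B_r(0)\to\R^3$ with
$T(0)=y$, and a smooth unit vector field $\bn$ on its image, with the
following properties.
\begin{enumerate}
\item We have $0.99|p-q|\leq|T(p)-T(q)|\leq1.01|p-q|$. The map
$X=T(\cdot,0)$ parametrizes an open subset $\Gamma$ of $\Sigma$, and
$\partial_3T(\cdot,0)=\nu\circ X$.
\item Let $x=T(p',t)$ with $t>0$ and $|(p',t)|\leq10^{-5}r$. Then $\bn(x)$
is the direction of a weighted average of $\nu\circ X$ over $B'_t(p')$, and
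\[
 |\nabla\bn(x)|\leq Ct^{-2}\int_{B'_t(p')}|A|\circ X .
\]
\item For the same $x$, if $|w|\leq200t$ and $w\cdot\bn(x)\leq-5t$, then
$x+w\in T(B_{r/10}\cap\{p_3<0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed surface has $\int|A|^2\geq8\pi$. We can therefore choose a compact
connected surface $S$ with nonempty smooth boundary and
$D_{9r}(y)\subset S\subset D_{10r}(y)$. Solve $-\Delta_\Sigma v=K_\Sigma$
in $S$ with $v=0$ on $\partial S$.

Let $G$ be the Green function of $S$ with pole $z$, and let $t$ be a
regular value of $G$. The degree $m$ of the Gauss map on $\{G>t\}$ is an
integer-valued function on $\mathbb S^2$. It satisfies
$\|m\|_{L^1}\leq\eps_0$, and its total variation is at most
$\int_{\{G=t\}}|A|$. The Sobolev inequality on $\mathbb S^2$ and the
identity $\int_{\{G=t\}}|\nabla G|=1$ give
\[
 \Bigl|\int_{\{G>t\}}K_\Sigma\Bigr|\leq\|m\|_{L^2}^2
 \leq C\Bigl(\int_{\{G=t\}}|A|\Bigr)^2
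 \leq C\int_{\{G=t\}}\frac{|A|^2}{|\nabla G|}.
\]
Integrating in $t$, we obtain $|v(z)|\leq C\eps_0$. It follows that
$\int_S|\nabla v|^2\leq C\eps_0^2$.

Multiplying the metric of $S$ by $e^{-2v}$ makes it flat. The exponential
map of this flat metric at $y$ is a conformal immersion
$X:B'_{8r}\to\Sigma$ with factor $e^{v}$. It satisfies
$|D^2X|\leq C(|A|+|\nabla v|)\circ X$. If $X$ is injective on $B'_s$, then
$\|D^2X\|_{L^2(B'_s)}\leq C\sqrt{\eps_0}$. For $p,q\in\overline{B'_s}$, we
apply the Poincar\'e and Sobolev inequalities on
$B'_s\cap B'_{2|p-q|}(p)$. They show that $X$ is within
$C\sqrt{\eps_0}|p-q|$ of an affine isometry on this set. Thus $X$ is
injective on $\overline{B'_s}$, and hence on a larger disc. By continuity,
$X$ is injective on $B'_{8r}$ and the bound for $D^2X$ holds there.

Let $\varphi$ be a smooth radial probability density supported in $B'_1$.
On $B_{5r}$ we define
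\[
 T(p',t)=\int(X+t\,\nu\circ X)(p'+t\omega)\,\varphi(\omega)\,d\omega .
\]
By Poincar\'e's inequality, $DT$ differs by at most $C\sqrt{\eps_0}$ from
the corresponding average of the frame $(DX,\nu\circ X)$. With the proper
orientation, it is therefore within $C\sqrt{\eps_0}$ of $SO(3)$. John's
theorem \cite{John61} states that such a map is within $C\sqrt{\eps_0}s$ of
a rigid motion on every ball of radius $s$ in its domain. This proves (1).

We let $\bn(T(p',t))$ be the direction of
$\int\nu(X(p'+t\omega))\varphi(\omega)\,d\omega$. Differentiation proves
(2). For $t\leq t'\leq2t$ we have
$|\partial_3T(p',t')-\bn(x)|\leq C\sqrt{\eps_0}$. Hence the rotation which
approximates $T$ on $B_{400t}((p',t))$ sends $e_3$ to within
$C\sqrt{\eps_0}$ of $\bn(x)$. This proves (3) when $\eps_0$ is small.
\end{proof}

We call $\Gamma$ the \emph{sheet} of $y$, and $T(\{\pm p_3>0\})$ its
positive and negative sides. The image of $T$ contains $B_{0.9r}(y)$. In
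this ball, $\Gamma$ is both open and closed in $\Sigma$.

\begin{lemma}\label{two}
Let $V\subset\Omega$ be connected, with diameter at most $10^{-6}r$, and
let $y_1\in\overline V\cap\Sigma$ be $r$-flat. Then all $r$-flat points of
$\overline V\cap\Sigma$ lie on the sheet $\Gamma_1$ of $y_1$ or on one
further sheet $\Gamma_2$. The set $V$ lies on the positive side of both.

If $\Gamma_2$ is needed, each sheet lies on the positive side of the other
in $B_{r/4}(y_1)$. Let $t_j$ be the third component of $T_j^{-1}$. Then
\begin{equation}\label{opposite}
 |\bn_1+\bn_2|\leq\frac1{20}\qquad\text{on }V\cap\{t_1=t_2\}.
\end{equation}
\end{lemma}

\begin{proof}
The set $V$ misses $\Gamma_1$, and near $y_1$ the domain coincides with the
positive side. So $V$ lies on that side. Let
$y_2\in\overline V\setminus\Gamma_1$ be $r$-flat. The connected set
$X_2(B'_{r/2})$ then misses $\Gamma_1$ and lies on its positive side. The
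same holds with the indices exchanged.

Put $E_j=T_j(B_{r/10}\cap\{p_3<0\})$. The set $E_1$ is connected, misses
$\Gamma_2$, and has $y_1$ in its closure. It therefore lies on the positive
side of $\Gamma_2$, so that $E_1\cap E_2=\varnothing$. Each $E_j$ fills
more than a third of $B_{0.102r}(y_1)$. Hence there is no third sheet.

If \eqref{opposite} failed at $x$, we would take
$w=-200t_1(\bn_1+\bn_2)/|\bn_1+\bn_2|$. Then $w\cdot\bn_j\leq-5t_j$ for
$j=1,2$, and Lemma~\ref{chart}(3) would put $x+w$ in $E_1\cap E_2$.
\end{proof}

We now set
\[
 Z_0=\cK_0\cup\{x\in\Omega:\ d_\Sigma(x)\geq L_0,\ f(u(x))<0\}.
\]
For $x\in\overline\Omega$, let $\varrho(x)$ be the supremum of the $r\geq0$
such that $\cB_r(x)$ misses $Z_0$ and all points of $\Sigma\cap\cB_r(x)$
are $r$-flat. The function $\varrho$ is $1$-Lipschitz for $\dd$, unless it
is identically infinite. We fix $\Lambda=10^9$.

\begin{lemma}\label{energy}
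If $y\in\Sigma$, $r\geq L_0^2$ and $\varrho(y)>\Lambda r$, then
\begin{equation}\label{locenergy}
 \int_{\cB_{20r}(y)}\cA^2\leq C,\qquad
 \int_{\cB_{\sqrt r}(y)}\cA^2\leq\frac C{\log r}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{two}, the set $\Sigma\cap\cB_{100r}(y)$ lies on two sheets.
Let $L_0\leq s\leq40r$, and let $\zeta$ be a linear cutoff between
$\cB_s(y)$ and $\cB_{2s}(y)$. Multiplying the equation by
$(\sup u-u)\zeta^2$, we find
\[
 \int_\Omega\sigma^2\zeta^2\leq C\int_\Omega|\nabla\zeta|^2
 +C\int_\Sigma\zeta^2+C\int_{\{f(u)<0\}}\zeta^2 .
\]
On the support of $\zeta$, the last region lies within distance $L_0$ of
the two sheets. Hence $\int_{\cB_s(y)}\sigma^2\leq Cs^2$. We now apply
\eqref{Ppos} to a linear cutoff and to a logarithmic cutoff of
$\dd(\cdot,y)$.
\end{proof}

Lemma~\ref{profile} therefore applies to any sequence of boundary points on
which $\varrho\to\infty$. Given $\eps\in(0,1)$, we fix
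$L\geq\max\{L_0+1,1/\eps\}$ with $g'\leq\eps/2$ on $[L-1,\infty)$. We split
the domain into
\[
 \cN=\{x\in\overline\Omega:d_\Sigma(x)\leq L\},\qquad
 U=\Omega\setminus\cN .
\]
We then choose $\kappa$ small in terms of $\eps$ and $L$. Finally, we
choose $r_\eps\geq100L^2$ so that every boundary point with
$\varrho\geq r_\eps/2$ is $(L,\kappa)$-regular. If $\varrho$ is bounded on
$\Sigma$, we drop the condition on $g$ and take $r_\eps$ so large that
there are no such points. Over regular points, $\cN$ is a normal collar,
and we denote its nearest point projection by $\pi$. Constants below are
independent of $\eps$, $L$ and $r$.

Let $\zeta$ be Lipschitz with compact support in $\{\varrho\geq r_\eps\}$.
We multiply the equation by
$(\sup u-u)\zeta^2\min\{1,(d_\Sigma-L+1)_+\}$. On the support of this
function $f(u)\geq0$, and $\sigma\leq\eps$ where $L-1<d_\Sigma<L$. We
obtain
\begin{equation}\label{tail}
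 \int_U\sigma^2\zeta^2\leq C\int_\Omega|\nabla\zeta|^2
  +C\eps\int_{\Omega\cap\{L-1<d_\Sigma<L\}}\zeta^2 .
\end{equation}

The function which separates the sheets is provided by the next lemma.

\begin{lemma}\label{convex}
There is a smooth $\psi:[-1,1]\to[0,1]$, equal to $0$ on $[-1,-0.9]$ and to
$1$ on $[0.9,1]$, with the following property. For each unit vector $n$,
the function $\psi_n(e)=\psi(e\cdot n)$ on $\mathbb S^2$ satisfies
\begin{equation}\label{hess}
 \Hess\psi_n(a,a)+\psi_n|a|^2\geq0\qquad\text{for all tangent vectors }a.
\end{equation}
\end{lemma}

\begin{proof}
Consider the support function of the set of vectors of length at most one
which make an angle at most $\pi/4$ with $n$. It is convex and
one-homogeneous. On $\mathbb S^2$ it equals one within distance $\pi/4$ of
$n$, and it vanishes within distance $\pi/4$ of $-n$. We average it over
rotations of angle at most $\pi/20$, with a smooth density invariant under
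conjugation. The result is smooth on $\mathbb S^2$ and depends only on
$e\cdot n$. Its convexity is equivalent to \eqref{hess}.
\end{proof}

In the next two propositions, $r\geq r_\eps$ and $E\subset\Sigma$ is a
compact set on which $\varrho>2\Lambda r$. We denote by $M$ the largest
number of points of $E$ whose mutual distances in $\Sigma$ are at least
$r$. We write $\cP_U$ for the integral defining $\cP$, restricted to $U$.

\begin{proposition}\label{extension}
Let $\zeta:\cN\to[0,1]$ be Lipschitz, with $|\nabla\zeta|\leq10/r$, and
suppose that $\zeta$ vanishes off the normal segments issuing from $E$.
Then $\zeta$ has an admissible extension $\widetilde\zeta$, supported
within $\dd$-distance $10r$ of $E$, such that
\[
 \cP_U(\widetilde\zeta)\leq C\sqrt\eps\,M .
\]
\end{proposition}

\begin{proof}
We reduce to a single disc, define the extension there, and estimate it by
means of \eqref{hess}.

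Let $\{y_i\}$ be a maximal $r$-separated subset of $E$. By
Lemma~\ref{chart} the discs $D_{2r}(y_i)$ have bounded overlap. So there
are $\chi_i\geq0$, supported in these discs, with $|\nabla\chi_i|\leq C/r$
and $\sum\chi_i^2=1$ on $E$. Suppose that each
$\zeta_i=\zeta\,(\chi_i\circ\pi)$ has been extended, and put
$\widetilde\zeta=(\sum\widetilde\zeta_i^2)^{1/2}$. Then
$\cP_U(\widetilde\zeta)\leq\sum\cP_U(\widetilde\zeta_i)$. It is therefore
enough to extend one $\zeta_i$ with
$\cP_U(\widetilde\zeta_i)\leq C\sqrt\eps$.

Write $\cB_s=\cB_s(y_i)$. We apply Lemma~\ref{two} to
$V=\Omega\cap\cB_{100r}$, at scale $\Lambda r$, with $\Gamma_1$ the sheet
of $y_i$. Let $\cN_j$ be the part of $\cN\cap\cB_{10r}$ lying over
$\Gamma_j$. Two points of $\cN_1$ can be joined in $\cN$ by a path of
length comparable to their Euclidean distance. This follows from
regularity for nearby points and from Lemma~\ref{chart}(1) for the others.
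Hence $\zeta_i|_{\cN_1}$ has a $C/r$-Lipschitz extension to $\R^3$ with
values in $[0,1]$. We multiply it by a linear cutoff between $\cB_{5r}$ and
$\cB_{10r}$, and call the product $\bar\zeta$.

Let $\psi_0:[0,2]\to[0,1]$ be a fixed Lipschitz function, equal to one on
$[0,1/20]$ and to zero on $[1/10,2]$. We set
\[
 \theta=\begin{cases}1,&t_1\leq t_2,\\
          \psi_0(|\bn_1+\bn_2|),&t_1>t_2,\end{cases}
 \qquad b=\theta\bar\zeta,\qquad
 \widetilde\zeta_i=b\,\psi(\nu\cdot\bn_1).
\]
By \eqref{opposite}, $\theta$ is locally Lipschitz. If there is only one
sheet, we take $\theta=1$ and omit all terms with index $2$.

We check the values on $\cN$. Let $x\in\cN_j$ and $z=\pi(x)$. Since $z$ is
regular, the positive side of $\Gamma_j$ in $B_{5L}(z)$ lies in the
boundary chart at $z$, and hence in $\Omega$. The other sheet therefore
misses $B_{5L}(z)$, so that $t_j(x)<t_{3-j}(x)$. Regularity and
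Lemma~\ref{chart}(2) also give $|\nu(x)-\bn_j(x)|\leq1/10$. On $\cN_1$ we
thus have $\theta=1$ and $\nu\cdot\bn_1>0.9$. On $\cN_2$, either $\theta=0$
or $\nu\cdot\bn_1<-0.9$. Hence $\widetilde\zeta_i=\zeta_i$ on $\cN$. The
function $\widetilde\zeta_i$ is admissible, because $\sigma\nabla\nu$ is
bounded.

Next, let $U'=U\cap\cB_{10r}$ and $Y=r^{-1}+|\nabla\bn_1|+|\nabla\bn_2|$.
Then $|\nabla b|\leq CY$. We claim that
\begin{equation}\label{Y}
 \int_{U'}\sigma^2Y^2\leq C\eps .
\end{equation}
For $z\in\Gamma_j$, the set $U'\cap B_s(z)$ is empty if $s<L$. For
$L\leq s\leq r$, we use \eqref{tail} with the product of cutoffs for
$B_s(z)$ and for $\cB_{10r}$. For $s>r$ we use only the second cutoff.
Since there are two sheets and $L\geq1/\eps$, this gives
\[
 \int_{U'\cap B_s(z)}\sigma^2\leq C\eps\min\{s,r\}^2\qquad(s>0).
\]
Thus the image of $\sigma^21_{U'}\,dx$ under $T_j^{-1}$ is a Carleson
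measure on the upper half-space, with norm at most $C\eps$. Carleson's
inequality \cite[Chapter~II, \S2]{Stein93} bounds the integral of the
squared averages $t^{-2}\int_{B'_t(p')}F$ against such a measure by
$C\eps\|F\|_{L^2}^2$. With $F=|A|\circ X_j$ and Lemma~\ref{chart}(2), this
proves \eqref{Y}.

It remains to estimate $\cP_U$. Let $\Xi(x)$ be the spherical gradient of
$\frac12\psi_{n}^2$ at $\nu(x)$, where $n=\bn_1(x)$. Then $\Xi\cdot\nu=0$.
The field $b^2\sigma\Xi$ is Lipschitz, has compact support, and vanishes on
$\cN$. We use its components to test $-\Delta u_k=f'(u)u_k$, and we sum
over $k$. Because $\Xi\cdot\nu=0$, the term with $f'$ vanishes and the
terms with $\nabla\sigma$ cancel. We are left with
\[
 \int_{U'}\sigma^2\,\nabla\nu:\nabla(b^2\Xi)=0 .
\]
We abbreviate $\psi=\psi(\nu\cdot\bn_1)$ and
$I=\sum_k|d\psi_{\bn_1}(\partial_k\nu)|^2$. By \eqref{hess},
\[
 \nabla\nu:\nabla\Xi\geq I-\psi^2|\nabla\nu|^2-C|\nabla\nu||\nabla\bn_1| .
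\]
Consequently
\[
 \int_{U'}b^2\bigl(\sigma^2I-\cA^2\psi^2\bigr)\leq C\int_{U'}\cA\,\sigma Y .
\]
We also have
$|\nabla\widetilde\zeta_i|^2\leq b^2I+C|\nabla\nu|Y+CY^2$. Using
\eqref{locenergy} and \eqref{Y}, we conclude that
\[
 \cP_U(\widetilde\zeta_i)\leq C\int_{U'}\bigl(\cA\,\sigma Y+\sigma^2Y^2\bigr)
 \leq C\sqrt\eps . \qedhere
\]
\end{proof}

We can now transfer stability to the boundary.

\begin{proposition}\label{surface}
Let $\eta:\Sigma\to[0,1]$ be Lipschitz and supported in $E$, with
$|\nabla\eta|\leq1/r$. Then
\begin{align}
 \int_\cN\cA^2(\eta\circ\pi)^2
   &\leq C\int_\Sigma|\nabla\eta|^2+C\sqrt\eps\,M,\label{gain}\\
 -\int_\Sigma K_\Sigma\eta^2
   &\leq\int_\Sigma|\nabla\eta|^2+C\sqrt\eps\,M .\label{gauss}
\end{align}
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities which tend to zero with $\kappa$, for fixed
$L$. The number $e_L=\int_0^Lg'^2$ lies between two positive constants. Let
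$\nu_s(y)=\nu(y+s\nu(y))$ for $0\leq s\leq L$. In normal coordinates over
$E$, the metric is a product up to a factor $1+o(1)$. Moreover
$\sigma=(1+o(1))g'(s)$ and $|\nu_s-\nu_0|=o(1)$. Hence
\begin{align}
 \int_\cN\sigma^2|\nabla(\eta\circ\pi)|^2
  &\leq(1+o(1))e_L\int_\Sigma|\nabla\eta|^2,\label{collarcost}\\
 \int_\cN\cA^2(\eta\circ\pi)^2
  &\geq(1-o(1))\int_0^Lg'(s)^2\int_\Sigma|\nabla\nu_s|^2\eta^2\,ds .
  \label{collargain}
\end{align}
The extension of $\eta\circ\pi$ from Proposition~\ref{extension} vanishes
on $\cK_0$. So \eqref{Ppos} gives
\begin{equation}\label{sharp}
 \int_\cN\cA^2(\eta\circ\pi)^2
 \leq(1+o(1))e_L\int_\Sigma|\nabla\eta|^2+C\sqrt\eps\,M .
\end{equation}
This proves \eqref{gain}.

Let $\omega$ be the area form of $\mathbb S^2$. Then
$\nu_0^*\omega=K_\Sigma\,dy$ and
$|\nu_s^*\omega|\leq\frac12|\nabla\nu_s|^2$. The normalized linear homotopy
from $\nu_0$ to $\nu_s$ gives $\nu_s^*\omega-\nu_0^*\omega=d\alpha_s$,
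where $|\alpha_s|\leq C|\nu_s-\nu_0|(|\nabla\nu_s|+|A|)$. Integration by
parts and Young's inequality yield
\[
 -2\int_\Sigma K_\Sigma\eta^2\leq(1+o(1))\int_\Sigma|\nabla\nu_s|^2\eta^2
  +o(1)\int_\Sigma\bigl(|\nabla\eta|^2+|A|^2\eta^2\bigr).
\]
Here $\int_E|A|^2\leq\eps_0M$. We average in $s$ with weight $g'^2/e_L$ and
use \eqref{collargain} and \eqref{sharp}. For small $\kappa$ this proves
\eqref{gauss}.
\end{proof}

\section{Area estimates and cutoff functions on the boundary}

In this section we use \eqref{gauss} to bound intrinsic area, as in
Pogorelov's argument \cite{Pog81}. We deduce that $\varrho$ grows linearly
away from a fixed set of nonflat points. We then bound the area near this
set in terms of curvature.

For a finite set $P\subset\Sigma$, let $\rho$ be the distance to $P$ in
$\Sigma$, and let $V(S)=\Area\{\rho<S\}$. Suppose that
$V(S)\leq\Theta S^2$ for $R\leq S\leq\lambda R$, where $\lambda\geq2$.
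Summing over dyadic annuli, we find
\begin{equation}\label{logcut}
 \int_\Sigma|\nabla\eta|^2\leq\frac{C\Theta}{\log\lambda},\qquad
 \text{where }\
 \eta=\min\Bigl\{1,\frac{(\log(\lambda R/\rho))_+}{\log\lambda}\Bigr\}.
\end{equation}

\begin{lemma}\label{fiala}
For every $S>0$,
\begin{align}
 V(S)&\leq S^2\Bigl(\pi\,\#P+\frac12\int_{\{\rho<S\}}|K_\Sigma|\Bigr),
   \label{jacobi}\\
 \frac{2V(S)}{S^2}&\leq C\,\#P-\int_\Sigma K_\Sigma(1-\rho/S)_+^2 .
   \label{GB}
\end{align}
\end{lemma}

\begin{proof}
Along a geodesic which minimizes the distance to $P$, the area element
satisfies $J''=-K_\Sigma J$, $J(0)=0$ and $J'(0)=1$. Hence
$J'\leq1+\int|K_\Sigma|J$. We integrate twice, and then integrate over all
initial points and directions. These geodesics do not cross, so we obtain
\eqref{jacobi}.

For a single point in a complete connected noncompact surface, \eqref{GB}
holds with $C=2\pi$ by \cite[Lemma~2.3, (2.12)]{BC14}. We reduce to this
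case by the construction in \cite[Lemma~4.3]{LLWWWW}. Given finitely many
boundary circles, it attaches to them a connected surface with one
cylindrical end, containing a point $p$ at distance at most $6$ from every
point of the circles. The total absolute curvature of the attached surface
is at most a constant times the sum of the number of circles, their length,
and their total absolute geodesic curvature.

We keep the components of $\Sigma$ which meet $P$, and remove the discs of
a small radius $t$ about $P$. We apply the construction after dilating by
$1/t$, and then scale back. The added absolute curvature is at most
$C\,\#P$. On the original surface, the distance from $p$ differs from
$\rho$ by at most $7t$. The inequality for $p$ gives \eqref{GB} as $t\to0$.
\end{proof}

\begin{proposition}\label{decay}
There are $r_0\geq1$ and $c_0>0$ with the following property. Let $Z$
consist of $Z_0$ and the points of $\Sigma$ which are not $r_0$-flat. If
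$D\geq r_0$ and $\cB_{2D}(x_0)\cap Z=\varnothing$, then
$\varrho(x_0)\geq c_0D$.
\end{proposition}

\begin{proof}
We will choose $\lambda$ large and then $\eps$ small. We put
$c_0=1/(4\lambda)$ and $r_0=8\Lambda r_\eps$. Note that $\varrho\geq r_0$
on the closure of $\cB_D(x_0)$.

Suppose that $\varrho(x_0)<c_0D$. Let $x$ maximize
$(D-\dd(\cdot,x_0))/\varrho$ on this closed ball, and put $a=\varrho(x)$.
Then $\cB_{2\lambda a}(x)\subset\cB_D(x_0)$, and $\varrho\geq a/2$ on
$\cB_{2\lambda a}(x)$. By the definition of $\varrho$, there is
$y\in\Sigma\cap\cB_{2a}(x)$ with
\begin{equation}\label{notflat}
 \int_{D_{20a}(y)}|A|^2>\eps_0 .
\end{equation}

We apply Proposition~\ref{surface} with $E=\overline{D_{\lambda a}(y)}$ and
$r=a/(8\Lambda)$. By Lemma~\ref{chart}, a disc of radius $r$ near $E$ is
covered by a bounded number of discs of radius $r/3$. Induction on the
radius therefore gives $M\leq C(\lambda)$. We choose $\eps$ so that
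$\sqrt\eps\,C(\lambda)\leq1/\lambda$.

Take $P=\{y\}$ and $\eta=(1-\rho/S)_+$. Then \eqref{gauss} and \eqref{GB}
give $V(S)\leq CS^2$ for $a\leq S\leq\lambda a$. We next insert in
\eqref{gain} the logarithmic cutoff between $21a$ and $\lambda a$. By
\eqref{trace} and \eqref{logcut},
\[
 \int_{D_{20a}(y)}|A|^2\leq\frac C{\log(\lambda/21)}+\frac C\lambda .
\]
For large $\lambda$ this contradicts \eqref{notflat}.
\end{proof}

The next estimate is the reason for measuring distance inside
$\overline\Omega$. A Euclidean ball could meet many flat sheets.

\begin{lemma}\label{area}
Let $F\subset\overline\Omega$ have $N$ points, and put
\[
 d=\dd(\cdot,F),\qquad \cE(s)=\int_{\{d<s\}}\cA^2 .
\]
For $s\geq1$, with constants independent of $F$,
\begin{equation}\label{areabound}
 \int_{\Sigma\cap\{d<s\}}|A|^2\leq C\cE(3s),\qquad
 \Area(\Sigma\cap\{d<s\})\leq Cs^2\bigl(N+\cE(Cs)\bigr).
\end{equation}
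\end{lemma}

\begin{proof}
The first bound follows by integrating \eqref{trace}. For the second, let
$r=10^7s$. For each $z\in F$, Lemma~\ref{two} puts the $r$-flat points of
$\Sigma\cap\cB_s(z)$ on two sheets. These points have total area at most
$CNs^2$.

Among the remaining points of $\Sigma\cap\{d<s\}$, we choose a maximal set
$P$ for which the discs $D_{10r}(y)$, $y\in P$, are disjoint. On each disc
$\int|A|^2>\eps_0$, so $\#P\leq C\cE(Cs)$. All the remaining points lie in
$\{\rho<20r\}$. We conclude by \eqref{jacobi} and the first bound.
\end{proof}

\section{Proofs of the classification theorems}

All three results follow from one estimate. Recall that $C_0$ is the
constant in \eqref{Ppos}.

\begin{proposition}\label{total}
We have $\int_\Omega\cA^2\leq2C_0$.
\end{proposition}

\begin{proof}
We select a bounded group of nonflat points and a suitable radius. We then
bound the area outside this group, and finally construct the test function.

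We may assume that $\cA\not\equiv0$. Fix $z_0\in\Omega$ and add it to the
set $Z$ of Proposition~\ref{decay}. There are $r_1\geq1$ and $\delta>0$
such that
\begin{equation}\label{quantum}
 \int_{\cB_{r_1}(z)}\cA^2\geq\delta\qquad\text{for every }z\in Z .
\end{equation}
For boundary points which are not $r_0$-flat, this follows from
\eqref{trace}. For $Z_0\setminus\cK_0$ it follows from Lemma~\ref{sign}.
For the compact set $\cK_0\cup\{z_0\}$ it follows from the connectedness of
$\Omega$.

We will choose a large $\lambda$, a small $\eps$, a large $R_0$ and a large
$D$, in this order. The constants $C$ do not depend on these choices. By
Lemma~\ref{clusters}, the component $\mathcal C$ of
$\bigcup_{z\in Z}B_D(z)$ containing $z_0$ is bounded. For large $D$ it
contains $\cK_0$. Let $F$ be a maximal subset of $Z\cap\mathcal C$ which is
$2r_1$-separated for $\dd$. It has a finite number $N\geq1$ of points. We
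define $d$ and $\cE$ as in Lemma~\ref{area}. By \eqref{quantum} and
\eqref{linear},
\[
 \delta N\leq\cE(s)\leq CNs\qquad(s\geq r_1).
\]

Choose $R\geq R_0$ at which $\cE(s)/s^2$ is at least half of its supremum
over $s\geq R_0$, and write $\cE_*=\cE(R)$. Then $R\leq CR_0^2$ and
$\cE(s)\leq2(s/R)^2\cE_*$ for $s\geq R$. Lemma~\ref{area} gives, for
$s\geq R$,
\begin{equation}\label{doubling}
 N+\int_{\Sigma\cap\{d<s\}}|A|^2+\frac{\Area(\Sigma\cap\{d<s\})}{s^2}
 \leq C\Bigl(\frac sR\Bigr)^2\cE_* .
\end{equation}

Since the bound for $R$ is independent of $D$, we can arrange that
$D\geq2(\lambda+6)R$. Every point of $Z$ has $d\leq2r_1$ or $d\geq2D$.
Proposition~\ref{decay} therefore gives $\varrho\geq c_0R/8$ on
$\{R/2\leq d\leq(\lambda+6)R\}$. We set
\[
 r=\frac{c_0R}{100\Lambda},\qquad
 E=\Sigma\cap\{R\leq d\leq(\lambda+4)R\}.
\]
For large $R_0$ we have $r\geq r_\eps$, and the results of Section~3 apply
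to $E$. Discs of radius $r/2$ centred on $E$ have area at least $cr^2$. So
\eqref{doubling} yields $M\leq C\lambda^4\cE_*$. We choose $\eps$ with
$\sqrt\eps\,\lambda^4\leq1/\lambda$.

Let $P$ be a maximal subset of $\Sigma\cap\{R\leq d\leq4R\}$ which is
$R$-separated in $\Sigma$. The same count gives $\#P\leq C\cE_*$. If $P$ is
empty, we read $\rho=\infty$ below. For $R\leq S\leq\lambda R$, we apply
\eqref{gauss} to
\[
 \min\{1,(d/R-1)_+\}\,(1-\rho/S)_+ .
\]
The first factor differs from one only in $\{d<2R\}$. By \eqref{doubling},
its effect on either side of \eqref{gauss} is at most $C\cE_*$. Hence
\[
 -\int_\Sigma K_\Sigma(1-\rho/S)_+^2\leq\frac{V(S)}{S^2}+C\cE_* ,
\]
and \eqref{GB} gives $V(S)\leq C\cE_*S^2$. The cutoff $\eta$ in
\eqref{logcut} therefore satisfies
\begin{equation}\label{smallcap}
 \eta=1\ \text{ on }\Sigma\cap\{R\leq d\leq4R\},\qquad
 \int_\Sigma|\nabla\eta|^2\leq\frac{C\cE_*}{\log\lambda}.
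\end{equation}

We now join this cutoff to the constant function near $F$. Let $\chi_0$ and
$\chi_1$ be nonnegative functions of $d$ with $\chi_0^2+\chi_1^2=1$ and
gradients at most $2/R$. We require that $\chi_0=1$ for $d\leq2R$ and
$\chi_0=0$ for $d\geq3R$. Put $\zeta=\chi_1\,(\eta\circ\pi)$ on the normal
segments over $E$, and $\zeta=0$ on the rest of $\cN$. With the extension
from Proposition~\ref{extension}, we define
\[
 \Phi=\bigl(\chi_0^2+\widetilde\zeta^2\bigr)^{1/2}.
\]

We estimate $\cP(\Phi)$ on three regions. On $\{d<R\}$ we have $\Phi=1$, so
this region contributes $-\cE_*$. On the rest of $\cN$, \eqref{smallcap}
shows that $\Phi=1$ for $d\leq3R$ and $\Phi=\eta\circ\pi$ for $d\geq3R$. By
\eqref{collarcost}, the contribution there is at most $C\cE_*/\log\lambda$.
On the rest of $U$, the contribution is at most
\[
 \int_U\sigma^2|\nabla\chi_0|^2+\cP_U(\widetilde\zeta)
 \leq\frac C{R^2}\int_{U\cap\{2R<d<3R\}}\sigma^2+\frac{C\cE_*}\lambda .
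\]
For the last integral we use \eqref{tail} with a cutoff supported in
$\{R\leq d\leq4R\}$. This set has volume at most $CNR^3$. By
\eqref{doubling}, the integral is at most $CNR+C\eps R^2\cE_*$.

Since $\Phi=1$ on $\cK_0$, it follows from \eqref{Ppos} that
\[
 -C_0\leq\cP(\Phi)\leq-\cE_*
 +C\cE_*\Bigl(\frac1{\log\lambda}+\frac1\lambda+\eps+\frac1{R_0}\Bigr).
\]
We choose the parameters so that the right side is at most $-\cE_*/2$. Then
$\cE_*\leq2C_0$. The set $\{d<R\}$ contains $\cB_{R_0/2}(z_0)$, and the
proposition follows by letting $R_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
Here $C_0=0$, so $\cA\equiv0$. We apply Lemma~\ref{profile} to a constant
sequence. In suitable coordinates, $\Sigma$ contains $\{x_3=0\}$, the
domain contains $\{x_3>0\}$, and $u=g(x_3)$ there. Since $\Omega$ is
connected, it equals this half-space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
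Proposition~\ref{total} and \eqref{trace} give $\int_\Sigma|A|^2<\infty$.
Hence only finitely many components of $\Sigma$ have $\int|A|^2>\eps_0$. On
any other component, every point is $r$-flat for every $r$. Given three
such components, we could join them by a bounded connected subset of
$\Omega$, and Lemma~\ref{two} would fail for large $r$. Thus $\Sigma$ has
finitely many components. Each is complete, with
$\int|K_\Sigma|<\infty$. By Huber's theorem \cite{Hub57}, it is
homeomorphic to a closed surface with finitely many points removed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{volume}]
We show that $u$ is stable. Suppose that $Q(\phi_0)<0$. By assumption
$\int_\Sigma\phi_0\neq0$, and we normalize this integral to be one. If the
support of $\phi$ misses that of $\phi_0$, then testing with
$\phi-(\int_\Sigma\phi)\phi_0$ gives
\begin{equation}\label{constraint}
 Q(\phi)\geq|Q(\phi_0)|\Bigl(\int_\Sigma\phi\Bigr)^2 .
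\end{equation}
In particular, $u$ is stable outside a compact set, and
Proposition~\ref{unit} applies. Since $\Sigma$ is unbounded, there are
functions $\phi_1,\phi_2,\ldots$ supported in disjoint boundary charts away
from $\phi_0$, with $\int_\Sigma\phi_j=1$ and $Q(\phi_j)\leq C$. For
$\phi=k^{-1}\sum_{j=1}^k\phi_j$ we have $Q(\phi)\leq C/k$. This contradicts
\eqref{constraint} for large $k$. Hence $u$ is stable, and
Theorem~\ref{stable} applies.
\end{proof}

\end{document}
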